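\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Exponential decay for polygonal plates]{A necessary and sufficient condition for exponential decay of the plate equation with localized damping in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the damping regions for which the energy of the semilinear hinged plate equation decays exponentially in a polygon drawn on the square grid and its diagonals. Decay holds if and only if the region meets every maximal band of periodic billiard trajectories. The same condition characterizes observability of the Schr\"odinger equation, and it is sufficient in every regular polygon. No damping is required near the vertices or the sides.
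\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the damped plate equation
\begin{equation}\label{eq}
u_{tt}+\Delta^2u+a(z)u_t+\alpha u+f(u)=0,\qquad (t,z)\in(0,\infty)\times\Omega,
\end{equation}
subject to hinged boundary conditions and initial conditions
\begin{equation}\label{bc}
u=\Delta u=0\ \text{ on }(0,\infty)\times\partial\Omega,\qquad u(0)=u_0,\quad u_t(0)=u_1 .
\end{equation}
Here $\Omega\subset\R^2$ is a bounded connected Lipschitz polygon, possibly with holes, $\alpha\ge0$, and
\begin{gather}
a:\Omega\to[0,\infty)\ \text{ is bounded and lower semicontinuous},\label{ha}\\
f\in C^\infty(\R),\quad \sup_{|s|\le R}|f^{(j)}(s)|\le C_R^{\,j+1}(j!)^2\ \text{ for all }R>0,\ j\ge0,\label{hf1}\\
sf(s)\ge0\ \text{ for all }s\in\R.\label{hf2}
\end{gather}
Thus $a$ may be continuous or the indicator function of an open set, and \eqref{hf1} holds for every real analytic $f$. The damping region is the open set $\omega=\{a>0\}$.

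Let $A=-\Delta$ be the Dirichlet Laplacian in $\Omega$. We interpret $\Delta^2$ with the conditions \eqref{bc} as $A^2$. The heat kernel bound gives $D(A^{3/4})\subset L^\infty(\Omega)$, so $D(A)$ is compactly embedded in $L^\infty(\Omega)$. Hence data in $\mathcal H=D(A)\times L^2(\Omega)$ give rise to a unique global solution $(u,u_t)\in C([0,\infty);\mathcal H)$. Its energy
\[
E(t)=\frac12\int_\Omega\big(|u_t|^2+|\Delta u|^2+\alpha|u|^2\big)\,dz+\int_\Omega F(u)\,dz,\qquad F(s)=\int_0^sf,
\]
satisfies $E'=-\int_\Omega a|u_t|^2$. We say that \emph{the energy decays exponentially} if there is $\gamma>0$ and, for each $E_0>0$, a constant $C$ such that
\begin{equation}\label{decay}
E(t)\le Ce^{-\gamma t}E(0)\quad\text{for all }t\ge0,\text{ whenever }E(0)\le E_0 .
\end{equation}

The decay problem for the semilinear plate equation was posed by Zuazua \cite{Zu}. Simsek and Khanmamedov \cite{SK} solved it in $\R^n$ for a damping that acts outside a ball. This leaves the question of how small the damping region may be. For the linear hinged plate in a smooth domain, Lebeau \cite{Le} showed that the geometric control condition is sufficient, by a reduction to observability of the Schr\"odinger equation. Loyola \cite{Lo}, building on \cite{LL}, proved that Schr\"odinger observability gives \eqref{decay} for analytic $f$. Geometric control is not necessary, however, and a geometric description of the observable sets is an open problem (see \cite{Lo}). Every nonempty open set is observable in a rectangle or a flat torus \cite{Ja,AM}, and on an Anosov surface \cite{DJN}. In the disc the set has to reach the boundary \cite{ALM}. To our knowledge, no necessary and sufficient condition was known for a plane domain whose billiard flow is not integrable.

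In a polygon the difficulty comes from the \emph{diffracting} vertices, those whose angle is not of the form $\pi/n$. Only rectangles and three triangles have no such vertex, and they unfold to flat tori. Hassell, Hillairet and Marzuola \cite{HHM} used the bouncing ball estimate of Burq and Zworski \cite{BZ} to show that the eigenfunctions of a polygon keep a fixed part of their mass in each neighbourhood of the set of vertices; see \cite{CGM} for polyhedra. Their argument does not follow a wave through a vertex, so it does not exclude concentration on trajectories that join two vertices. In the opposite direction, Bogomolny and Schmit \cite{BS} predicted that diffraction confines certain states, called superscars, to bands of periodic trajectories. Cutting off a plane wave inside a band gives only $\|(A-\lambda)u\|=O(\|u\|)$. Such quasimodes exist in a rectangle as well, and they do not prevent decay.

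Our aim is to settle both points, and with them the decay problem, for the following class. A \emph{grid polygon} is one whose vertices lie in $\Z^2$ and whose sides are horizontal, vertical, or of slope $\pm1$. Examples are L-, T- and U-shaped plates, plates with rectangular holes, and rectangles with bevelled corners. Billiard trajectories extend by continuity through the vertices that do not diffract. A periodic trajectory can therefore be moved parallel to itself, to either side, until it meets a diffracting vertex. The open subset of $\Omega$ swept out in this way is called a \emph{band}.

The proof expands a quasimode in Fourier series along the bands. The waves that could concentrate on the edge of a band have one-sided spectrum, and the uniqueness theorem for holomorphic functions bounds them without any parametrix for the diffraction (Lemma \ref{key}). This yields sufficiency (Lemma \ref{suff}). For necessity we combine the same bound with spectral averaging and construct superscars whose spectral width tends to zero (Lemma \ref{scar}).

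We prove the following theorem.

\begin{theorem}\label{main}
Let \eqref{ha}--\eqref{hf2} hold, and let $\Omega$ be a grid polygon with at least one diffracting vertex. Then the following statements are equivalent.
\begin{itemize}
\item[(i)] The set $\omega$ meets every band.
\item[(ii)] The energy of \eqref{eq}--\eqref{bc} decays exponentially.
\item[(iii)] There are $T,C>0$ such that
\[
\|v\|_{L^2(\Omega)}^2\le C\int_0^T\!\!\int_\Omega a\,|e^{-itA}v|^2\,dz\,dt\quad\text{for all }v\in L^2(\Omega).
\]
\end{itemize}
Moreover, {\rm(i)} implies {\rm(ii)} and {\rm(iii)} if $\Omega$ is a regular polygon with at least five sides, or a union of cells of the equilateral triangular grid with at least one diffracting vertex.
\end{theorem}

\begin{remark}
If $\Omega$ is a union of unit squares of the grid, then (i) holds as soon as $a>0$ at the centre of each square (Remark \ref{centres}). Three arbitrarily small discs thus stabilize the L-shaped plate made of three squares. On the other hand, each of its two end squares is a band. If the damping vanishes on one of them, exponential decay fails even when $a=1$ in the interior of the remaining rectangle.
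\end{remark}

\begin{remark}
We do not know whether (i) is necessary in regular polygons. On the triangular grid it is not necessary in general (Remark \ref{rhombus}). Compared with \cite{SK}, we impose no growth condition on $f$, but we require more regularity, and the constant $C$ in \eqref{decay} may depend on $E_0$. The Gevrey bounds in \eqref{hf1} are used only in Lemma \ref{nonlin}.
\end{remark}

\section{Proof of Theorem 1.1}

We first recall the unfolding of $\Omega$; see \cite{MT}. For a side $e$, let $r_e$ be the linear reflection that fixes the direction of $e$. These reflections generate a finite group $\mathcal D$. Let $X$ be the quotient of $\overline\Omega\times\mathcal D$ by the relations $(z,g)\sim(z,gr_e)$, $z\in e$, and let $\varpi:X\to\overline\Omega$ be the projection. The maps $(z,g)\mapsto gz$ make $X$ a compact connected translation surface, so directions are globally defined on it. A vertex of angle $\pi m/n$, in lowest terms, gives points of cone angle $2\pi m$. Let $\Sigma\ne\emptyset$ be the set of those with $m\ge2$. The group $\mathcal D$ acts on $X$ by $g'(z,g)=(z,g'g)$. Let $A_X$ be the operator associated with the form $\int_X|\nabla u|^2$ on $H^1(X)$. Then $A$ is identified with the restriction of $A_X$ to the \emph{odd} functions, those with $u\circ g=(\det g)u$ for all $g\in\mathcal D$. Norms without a subscript are $L^2$ norms.

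A \emph{saddle connection} is a straight segment in $X\setminus\Sigma$ with both endpoints in $\Sigma$. A \emph{cylinder} is a maximal annulus $Z=(\R/L\Z)_x\times(0,H)_y$ of parallel closed geodesics in $X\setminus\Sigma$. The bands are the sets $\varpi(Z)\cap\Omega$. A direction is \emph{periodic} if $X\setminus\Sigma$ is a finite union of cylinders and saddle connections in that direction.

Given a periodic direction, we take it to be horizontal, and we denote by $\Gamma$ the graph formed by $\Sigma$ and the horizontal saddle connections. Each horizontal cylinder has two boundary circles $c$, of length $L_c=L$, which run along $\Gamma$. Each edge of $\Gamma$ is bordered by two such circles, one from each side; we call them \emph{adjacent}. The graph cuts a neighbourhood of a point of $\Sigma$ into half-discs, and consecutive half-discs belong to adjacent circles. Hence any two circles in the same component of $\Gamma$ are joined by a chain of adjacent circles.

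\begin{lemma}\label{geom}
Let $\Omega$ be any of the polygons in Theorem \ref{main}.

{\rm(a)} The direction of every saddle connection is periodic.

{\rm(b)} In a periodic direction, let $\Gamma_0$ be a component of $\Gamma$. The length of each edge of $\Gamma_0$ is a rational linear combination of the lengths $L_c$ of the circles in $\Gamma_0$.
\end{lemma}

\begin{proof}
For the square and triangular grids, the vertices lie in a lattice $\mathcal L$ that is invariant under $\mathcal D$. Then $(z,g)\mapsto gz$ defines a finite branched covering $X\to\R^2/\mathcal L$, and $\Sigma$ lies over $0$. A saddle connection is parallel to a primitive vector of $\mathcal L$, and all geodesics of the torus in that direction are closed. This gives (a). All the lengths in (b) are multiples of the length of that vector, which gives (b). The regular hexagon is included in this case.

Let $\Omega$ be a regular $N$-gon, $N\ge5$, $N\neq6$. Let $X'$ be obtained by gluing opposite sides of $\Omega$ if $N$ is even, and parallel sides of $\Omega$ and $-\Omega$ if $N$ is odd. Then $X$ is a finite branched cover of $X'$, and $\Sigma$ is the preimage of the vertices. By Veech \cite{V1,V2}, the direction of any saddle connection of $X'$ is mapped by an affine automorphism of $X'$ to a direction perpendicular to a symmetry axis of $\Omega$. Properties (a) and (b) are preserved by affine maps and pass from $X'$ to $X$. So it suffices to consider such a direction on $X'$.

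The chords through the vertices in this direction, of lengths $s_0,\dots,s_l$, cut $\Omega$ into trapezoids; the first or last chord may be a point. Each trapezoid forms a cylinder with its image under the rotation by $\pi$, and the length of this cylinder is $s_j+s_{j+1}$ or half of it. This proves (a). The rotation by $\pi$ preserves each of these cylinders and acts transitively on the one or two cone points of $X'$. Hence every component of the graph borders every cylinder. Modulo the rational span of the lengths of the cylinders, $s_j\equiv(-1)^js_0$. If one chord is a point, (b) follows. Otherwise $N$ is even, $l=N/2-1$, and $s_j$ is proportional to $\sin((2j+1)\pi/N)$. Then $0=\sum_j(-1)^js_j\equiv(l+1)s_0$, and (b) follows again.
\end{proof}

\begin{remark}\label{centres}
For a grid polygon, both boundary circles of a cylinder lie over the closed geodesic through $0$. The closure of the cylinder therefore maps onto $\R^2/\Z^2$, and contains a point over $(\frac12,\frac12)$. So the closure of every band contains the centre of a square of the grid.
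\end{remark}

\begin{lemma}\label{ode}
Let $I=(0,H)$, let $I_0\Subset I$ be an open interval, and let $-g''-\nu g=q$ on $I$, with $\nu\in\R$. Put $m=\|g\|_{L^2(I)}+\|q\|_{L^2(I)}$.

{\rm(a)} If $\nu\ge-M$, then $|g|+(1+|\nu|)^{-1/2}|g'|\le C_M(\|g\|_{L^2(I_0)}+\|q\|_{L^2(I)})$ on $\overline I$.

{\rm(b)} If $\nu=-\kappa^2$ with $\kappa\ge1$, then $\|g\|_{L^2(I_0)}\le Cm/\kappa$ and
\begin{gather*}
|g(y)|\le|g(0)|e^{-\kappa y}+|g(H)|e^{-\kappa(H-y)}+Cm,\\
|g'(0)+\kappa g(0)|+|g'(H)-\kappa g(H)|\le Cm .
\end{gather*}
\end{lemma}

\begin{proof}
Variation of constants reduces (a) to the case $q=0$. That case follows from compactness for bounded $\nu$, and from the asymptotic orthogonality of $e^{\pm i\sqrt\nu y}$ on $I_0$ for large $\nu$. In (b), the first bound follows by multiplying the equation by $\chi^2\bar g$, where $\chi\in C_c^\infty(I)$ equals $1$ on $I_0$. The second holds because the Dirichlet Green function is at most $e^{-\kappa|y-y'|}/(2\kappa)$. For the third, multiply the equation by $\chi(y)e^{-\kappa y}$, where $\chi=1$ near $0$ and $\chi=0$ near $H$, and integrate by parts. The endpoint $H$ is symmetric.
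\end{proof}

Fix a periodic direction and let $k\ge1$. We call $u\in D(A_X)$ \emph{$k$-admissible} if
\[
\|u\|+\|(A_X-k^2)u\|\le1 .
\]
On each horizontal cylinder we write such a function as
\[
u=e^{ikx}\sum_\tau u_\tau(y)e^{i\tau x},\qquad k+\tau\in\tfrac{2\pi}{L}\Z .
\]
Lemma \ref{ode} applies to $u_\tau$ with $\nu=k^2-(k+\tau)^2$, and the corresponding numbers $m_\tau$ satisfy $\sum m_\tau^2\le C$. We call $\tau$ \emph{oscillatory} if $\nu\ge-1$. Otherwise we call it \emph{evanescent} and put $\kappa_\tau=\sqrt{-\nu}$.

For a boundary circle $c$, let $\phi_{c,\tau}$ be the value of $u_\tau$ at the corresponding endpoint. Let $\sqrt{2k}\,\psi_{c,\tau}$ be the derivative of $u_\tau$ there, taken into the cylinder. By Lemma \ref{ode},
\begin{equation}\label{coef}
\begin{aligned}
|\phi_{c,\tau}|+(1+|\tau|)^{-1/2}|\psi_{c,\tau}|&\le Cm_\tau&&\text{for oscillatory }\tau,\\
|\sqrt{2k}\,\psi_{c,\tau}+\kappa_\tau\phi_{c,\tau}|&\le Cm_\tau&&\text{for evanescent }\tau .
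\end{aligned}
\end{equation}
Define the distributions $\Phi_c=\sum\phi_{c,\tau}e^{i\tau x}$ and $\Psi_c=\sum\psi_{c,\tau}e^{i\tau x}$ on $\R$. When we consider an open edge $J$ bordered by $c$ and $c'$, we move the origin on $c'$ so that both circles induce the same coordinate on $J$. Since $u\in H^2_{\rm loc}(X\setminus\Sigma)$,
\begin{equation}\label{glue}
\Phi_c=\Phi_{c'},\qquad\Psi_c=-\Psi_{c'}\qquad\text{on }J .
\end{equation}
Let $V\in H^1(X)$ have the traces $e^{ikx}\sum V_{c,\tau}e^{i\tau x}$. Integrating by parts, mode by mode, in the identity $(A_Xu,V)=(\nabla u,\nabla V)$, we get
\begin{equation}\label{green}
\sum_cL_c\sum_\tau\psi_{c,\tau}\overline{V_{c,\tau}}=0 .
\end{equation}
The series converges absolutely by \eqref{coef}, because the traces of $u$ and $V$ belong to $H^{1/2}$. Oscillatory frequencies satisfy $|\tau|\le2k+1$. So the choice $V=u$ and \eqref{coef} give
\begin{equation}\label{energy}
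\sum_{\tau\text{ evanescent}}\kappa_\tau|\phi_{c,\tau}|^2\le Ck .
\end{equation}

We shall use the following facts about functions that are holomorphic in the half-plane $\{\zeta=x+i\eta:\eta>0\}$ and bounded by $C(1+\eta^{-\beta})$ for some $\beta$; see \cite[Section 3.1]{Ho}. They have boundary values in $\mathcal D'(\R)$. Locally uniform convergence with a common bound of this form implies convergence of the boundary values. If two such functions, defined in opposite half-planes, have the same boundary values on an interval, then they continue each other across it. In particular, a function whose boundary value vanishes on an interval is zero.

For a series $G=\sum_{\tau>0}b_\tau e^{i\tau\zeta}$ we write $D^{1/2}G=\sum\sqrt\tau\,b_\tau e^{i\tau\zeta}$. Termwise integration shows that
\begin{equation}\label{half}
D^{1/2}G(\zeta)=-i\int_0^\infty\frac{G'(\zeta+i\sigma)}{\sqrt{\pi\sigma}}\,d\sigma,\qquad
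G(\zeta)=\int_0^\infty\frac{D^{1/2}G(\zeta+i\sigma)}{\sqrt{\pi\sigma}}\,d\sigma .
\end{equation}
By Cauchy's estimate, $|G|\le\eta^{-1/2}$ therefore implies $|D^{1/2}G|\le C\eta^{-1}$.

The next lemma replaces \eqref{energy}, at bounded $\tau$, by a bound that does not grow with $k$.

\begin{lemma}\label{key}
There are $C$ and $k_0$ such that, for all $k\ge k_0$ and all $k$-admissible $u$, the functions
\[
P_c(\zeta)=\sum_{\tau>0\text{ evanescent}}\phi_{c,\tau}e^{i\tau\zeta}
\]
satisfy $|P_c(x+i\eta)|\le C(1+\eta^{-1/2})$ for $x\in\R$, $\eta>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the remainders.} Write $\Phi_c=P_c+R_c$ and $\Psi_c=-D^{1/2}P_c+\widetilde R_c$. We claim that the coefficients of $R_c$ and $\widetilde R_c$ satisfy
\begin{equation}\label{rem}
\sum_{|\tau|\le T}|R_{c,\tau}|\le CT^{1/2},\qquad\sum_{|\tau|\le T}|\widetilde R_{c,\tau}|\le CT\qquad(T\ge1).
\end{equation}
For the oscillatory terms, and for the errors $O(m_\tau)$ in \eqref{coef}, this follows from the Cauchy--Schwarz inequality. Summing over the evanescent $\tau$ with $|\tau|\le T$, we get from \eqref{energy}
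\begin{equation}\label{cs}
k^{-1/2}\sum\kappa_\tau|\phi_{c,\tau}|\le C\Big(\sum\kappa_\tau\Big)^{1/2}\le C(k+T).
\end{equation}
Negative evanescent $\tau$ occur only if $T\ge2k$. For them \eqref{cs} gives the second bound in \eqref{rem}. The first follows from \eqref{energy} and $\sum\kappa_\tau^{-1}\le C(1+\log(T/k))\le CT/k$. For positive evanescent $\tau$ we have $\kappa_\tau^2=2k\tau+\tau^2$, so
\[
0\le\frac{\kappa_\tau}{\sqrt{2k}}-\sqrt\tau\le\min\Big(1,\frac Tk\Big)\frac{\kappa_\tau}{\sqrt{2k}},
\]
and \eqref{cs} applies again. This proves \eqref{rem}. Consequently, for every test function $\varphi$, all $x_0\in\R$ and bounded $\eta_0>0$,
\begin{equation}\label{rem2}
\eta_0^{1/2}|\langle R_c(x_0+\eta_0\,\cdot),\varphi\rangle|+\eta_0|\langle\widetilde R_c(x_0+\eta_0\,\cdot),\varphi\rangle|\le C_\varphi .
\end{equation}

\textbf{Step 2: frequencies away from zero.} It is enough to show that each sequence of admissible functions with $k\to\infty$ has a subsequence along which the asserted bound holds. We pass to subsequences freely.

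We may assume that on each circle $c$ the smallest positive evanescent frequency converges. If the limit is $0$, we denote this frequency by $\tau_c$ and put $p_c=\phi_{c,\tau_c}$. Otherwise we put $\tau_c=p_c=0$. The frequencies of $P_c^*=P_c-p_ce^{i\tau_c\zeta}$ are then bounded below by a fixed $\delta>0$. Set
\[
M_1=\max_c\sup_{x,\eta}\eta^{1/2}|P_c^*(x+i\eta)|,\qquad M_2=\max_c\sqrt{\tau_c}\,|p_c|,\qquad M=M_1+M_2 .
\]
These numbers are finite by \eqref{energy}. We claim that $M$ is bounded. Suppose instead that $M\to\infty$.

Assume first that $M_1\ge2\eps M$ for some fixed $\eps>0$. Choose $c,x_0,\eta_0$ with $\eta_0^{1/2}|P_c^*(x_0+i\eta_0)|\ge\eps M$. The coefficients of $P_c^*$ are at most $M_1e^\tau$, so $|P^*_c|\le CM_1e^{-\delta\eta}$ for $\eta\ge2$. Hence $\eta_0$ is bounded. Since $|P_c^*|$ is periodic in $x$, we may assume that $x_0\in\overline J$ for a fixed edge $J$, bordered by $c$ and $c'$. Put
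\[
G(\zeta)=\frac{\eta_0^{1/2}}MP_c^*(x_0+\eta_0\zeta),\qquad\widetilde G(\zeta)=\frac{\eta_0^{1/2}}MP_{c'}^*(x_0+\eta_0\zeta).
\]
Both functions are bounded by $\eta^{-1/2}$. By Montel's theorem we may assume that they converge locally uniformly, and we keep the same letters for the limits. The identities \eqref{half} pass to the limit, and $|G(i)|\ge\eps$.

We may also assume that the sets $(J-x_0)/\eta_0$ contain a fixed open interval. On this interval we rescale the two relations \eqref{glue}, differentiate them once, and pass to the limit. The remainders disappear by \eqref{rem2}. The terms containing $p_c$ and $p_{c'}$ disappear because $\tau_c|p_c|\le\sqrt{\tau_c}\,M=o(M)$. Thus the derivatives of $G-\widetilde G$ and of $D^{1/2}(G+\widetilde G)$ have zero boundary values on an interval. These two functions are therefore constant. They tend to zero as $\eta\to\infty$, so they vanish. By \eqref{half}, $G=\widetilde G=0$, a contradiction. Hence $M_1=o(M)$.

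Now test \eqref{glue} on any edge with a fixed function of integral one. Since $e^{i\tau_cx}=1+O(\tau_c)$ on the edge, we obtain
\begin{equation}\label{pp}
|p_c-p_{c'}|+\big|\sqrt{\tau_c}\,p_c+\sqrt{\tau_{c'}}\,p_{c'}\big|\le C(1+M_1)+o(M_2).
\end{equation}
It follows that $(\sqrt{\tau_c}+\sqrt{\tau_{c'}})|p_c|=o(M)$. So $M_2=o(M)$ as well, which is impossible. We have shown that $M$ is bounded. Together with \eqref{rem}, this gives
\begin{equation}\label{psi}
|\psi_{c,\tau}|\le C(1+|\tau|)\quad\text{for all }c\text{ and }\tau .
\end{equation}

\textbf{Step 3: the lowest frequency.} It remains to bound $p_c$. Suppose that $\rho=|p_{c_0}|\to\infty$, and let $\Gamma_0$ be the component that contains $c_0$. Put $W_c(x)=p_ce^{i(k+\tau_c)x}$. By \eqref{pp}, $W_c-W_{c'}=O(1)$ uniformly on every closed edge bordered by $c$ and $c'$. Hence $|p_c|=\rho+O(1)$, and in particular $\tau_c>0$, for all circles $c$ in $\Gamma_0$. Let $\tau_*\to0$ be the largest of these $\tau_c$.

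At a vertex of $\Gamma_0$, the values that the functions $W_c$ take in the different half-discs agree up to $O(1)$. Along an edge of length $\ell$ they are multiplied by $e^{ik\ell}(1+o(1))$. Therefore
\[
e^{ik\ell(\gamma)}\to1,\qquad\ell(\gamma)=\int_\gamma dx,
\]
for each closed path $\gamma$ in $\Gamma_0$. By Lemma \ref{geom}(b), some nonzero integer multiple $N_0\ell(\gamma)$ is an integer combination of the $L_c$. Since $e^{ikL_c}=e^{-i\tau_cL_c}$, we get $e^{ikN_0\ell(\gamma)}=1+O(\tau_*)$. As $e^{ik\ell(\gamma)}\to1$, it follows that
\[
e^{ik\ell(\gamma)}=1+O(\tau_*).
\]

We can thus construct a continuous function $V$ of modulus one on $\Gamma_0$ as follows. On a spanning tree we require $V'=ikV$. On each remaining edge we take $V=\mathrm{const}\cdot e^{i(kx+\epsilon\vartheta(x))}$, where $\epsilon=O(\tau_*)$, and $\vartheta$ is a fixed smooth real function equal to $0$ near one end and to $1$ near the other. We extend $V$ to the neighbouring cylinders by multiplying it by cutoffs in $y$. The extension belongs to $H^1(X)$ and vanishes on $\Gamma\setminus\Gamma_0$.

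On each circle in $\Gamma_0$, the function $e^{-i(k+\tau_c)x}V$ is smooth and periodic, and its derivatives of positive order are $O(\tau_*)$. Hence $|V_{c,\tau_c}|\to1$, and $|V_{c,\tau}|\le C\tau_*(1+|\tau|)^{-3}$ for $\tau\ne\tau_c$. Now \eqref{green}, \eqref{coef} and \eqref{psi} yield
\[
\Big|\sum_{c\subset\Gamma_0}L_c\kappa_{\tau_c}\,p_c\overline{V_{c,\tau_c}}\Big|\le C(1+\sqrt k\,\tau_*).
\]
On $c$ we have $W_c\overline V=p_c\overline{V_{c,\tau_c}}\,(1+o(1))$. Comparing adjacent circles, we see that the ratio of any two of the numbers $p_c\overline{V_{c,\tau_c}}$ tends to $1$. The left side is therefore at least $C^{-1}\rho\max_c\kappa_{\tau_c}$. But $\max_c\kappa_{\tau_c}\ge\max(1,\sqrt{k\tau_*})$, so $\rho$ is bounded. This contradiction proves the lemma.
\end{proof}

As a consequence, eigenfunctions and quasimodes cannot concentrate on saddle connections.

\begin{lemma}\label{noconc}
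For $k\ge k_0$, $0<\eps<1$ and every $k$-admissible $u$,
\[
\int_{\{\operatorname{dist}(\cdot,\Gamma)<\eps\}}|u|^2\le C\eps^{1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{ode} and Parseval's identity, the integral is at most
\[
C\eps+C\sum_c\sum_{\tau\text{ evanescent}}|\phi_{c,\tau}|^2\min(\eps,\kappa_\tau^{-1}).
\]
Let $T\ge1$. Lemma \ref{key} with $\eta=1/T$ shows that the terms with $0<\tau\le T$ contribute at most $C\eps T$. For $\tau>T$ we have $\kappa_\tau^2\ge2kT$, so by \eqref{energy} these terms contribute at most $C/T$. The negative evanescent frequencies of $u$ correspond to the positive ones of $\bar u$, which is also admissible. It remains to take $T=\eps^{-1/2}$.
\end{proof}

\begin{lemma}\label{suff}
Let $\Omega$ be any of the polygons in Theorem \ref{main}, and let $\omega$ meet every band. Then
\begin{equation}\label{res}
\|u\|\le C\|(A-\lambda)u\|+C\|\sqrt a\,u\|\qquad\text{for all }u\in D(A),\ \lambda\in\R .
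\end{equation}
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\|u\|=1$, $(A-\lambda)u\to0$ and $\sqrt a\,u\to0$. By lower semicontinuity of $a$, we have $u\to0$ in $L^2_{\rm loc}(\omega)$. Clearly $\lambda$ is bounded below. If it had a bounded subsequence, we would obtain in the limit an eigenfunction that vanishes on $\omega\ne\emptyset$, contrary to analyticity. So $\lambda=k^2\to\infty$.

Regard $u$ as an odd function on $X$ and normalize it again. After extraction, $|u|^2$ converges weakly to a probability measure $\mu_0$ on $X$, and $u$ has a semiclassical measure $\mu$ over $X\setminus\Sigma$ at the scale $1/k$; see \cite[Chapter 5]{Zw}. The measure $\mu$ is carried by $(X\setminus\Sigma)\times\mathbb S^1$, is locally invariant under the geodesic flow, and vanishes over $\varpi^{-1}(\omega)$. Since $\|\nabla u\|=O(k)$, it projects to the restriction of $\mu_0$ to $X\setminus\Sigma$.

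In a direction without saddle connections, every maximal trajectory is dense in $X$ \cite[Theorem 1.8]{MT}. By Lemma \ref{geom}(a), $\mu$ is therefore carried by the countably many periodic directions. For each of them Lemma \ref{noconc} gives $\mu_0(\Gamma)=0$. In particular $\mu_0(\Sigma)=0$. We shall reach the contradiction $\mu_0=0$ by showing that $\mu(Z\times\{\theta\})=0$ for every cylinder $Z$ with direction $\theta$. Here we follow \cite{BZ,HHM}.

Write $Z=\mathbb T\times(0,H)$, $\mathbb T=\R/L\Z$. By assumption, $Z\cap\varpi^{-1}(\omega)$ contains a rectangle. By invariance there are an open interval $I_0\Subset(0,H)$ and $\delta>0$ such that $\mu$ vanishes on $\mathbb T\times\overline{I_0}\times\{|\theta'-\theta|<\delta\}$. Take any intervals $I_0\subset I_1\Subset I\Subset(0,H)$. Let $\chi\in C_c^\infty(0,H)$ equal $1$ near $\overline I$, and let $b\in C_c^\infty(\{|\xi-\theta|<\delta\})$ satisfy $b(\theta)=1$. On $\mathbb T\times\R$ put
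\[
w=b(-i\nabla/k)(\chi(y)u).
\]
Then $w$ is bounded in $L^2$ and tends to zero in $L^2(\mathbb T\times I_0)$. The Fourier multiplier commutes with $\Delta$, and its kernel is $O(k^{-\infty})$ away from the diagonal. Hence $(\Delta+k^2)w\to0$ in $L^2(\mathbb T\times I)$.

Apply Lemma \ref{ode}(a) on $I$ to the Fourier modes of $w$ with $\nu\ge-M$. To the other modes apply the first bound of Lemma \ref{ode}(b), with $I_1$ in place of $I_0$. We obtain $\limsup\|w\|^2_{L^2(\mathbb T\times I_1)}\le C/M$ for every $M\ge1$. Thus $\mu(\mathbb T\times I_1\times\{\theta\})=0$. Since $I_1$ was arbitrary, the proof is complete.
\end{proof}

We turn to necessity. We need a quantitative form of spectral averaging, in the spirit of \cite{SW}.

\begin{lemma}\label{aver}
Let $Y$ be a finite disjoint union of circles, let $B=-\partial_y^2$ on $L^2(Y)$, let $\Pi$ be a unitary operator on $L^2(Y)$, and put $U_s=\Pi e^{-isB}$. For $0<s_0<1/2$, let $Q$ be the spectral projection of $B$ for the interval $[s_0^{-3/4},s_0^{-3/2}]$. Then there is $s\in[s_0,2s_0]$ such that
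\[
\|Qw\|\le Cs_0^{1/8}\big(\|w\|+s_0^{-1}\|(1-U_s)w\|\big)\quad\text{for all }w\in L^2(Y),
\]
where $C$ depends only on $Y$.
\end{lemma}

\begin{proof}
Let $r=1-s_0$, and let $e$ be a normalized eigenfunction of $B$ with eigenvalue $b>0$. For $\operatorname{Im}s\le0$ the operator $U_s$ is a contraction. Put $v_e(s)=(1-rU_s)^{-1}e$ and
\[
h(s)=2\operatorname{Re}(v_e(s),e)-1=\|v_e(s)\|^2-r^2\|U_sv_e(s)\|^2 .
\]
The function $h$ is nonnegative, bounded and continuous in the closed lower half-plane, and harmonic inside. At $s=-is_0$ we have $U_s=\Pi e^{-s_0B}$, so
\[
h\ge(1-e^{-2s_0b})|(v_e,e)|^2\ge\tfrac14(1-e^{-2s_0b})h^2 .
\]
Thus $h(-is_0)\le C(1+(s_0b)^{-1})$. For real $s$ we have $h(s)\ge s_0\|v_e(s)\|^2$. We now apply Poisson's formula at $-is_0$ and sum over an orthonormal basis of eigenfunctions in the range of $Q$. This gives
\[
\frac1{s_0}\int_{s_0}^{2s_0}\sum_e\|v_e(s)\|^2\,ds\le\frac C{s_0}\sum_e\Big(1+\frac1{s_0b}\Big)\le Cs_0^{-7/4}.
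\]
Choose $s$ for which the integrand is at most $Cs_0^{-7/4}$. The lemma follows, because $(w,e)=((1-rU_s^*)w,v_e(s))$ and $\|(1-rU_s^*)w\|\le\|(1-U_s)w\|+s_0\|w\|$.
\end{proof}

In the next two lemmas $\Omega$ is a grid polygon. Fix a periodic direction $\theta$; it is parallel to a lattice vector. After a dilation we may assume that the projection of the lattice on this direction is $\Z$. Then
\[
x=\theta\cdot gz\pmod 1
\]
is a well-defined function on $X$, and it vanishes on $\Sigma$. We choose the horizontal coordinates on the cylinders to agree with it modulo $1$. All the lengths $L$ are integers. We take $k\in2\pi\N$, so that $\tau$ runs through the fixed set $\frac{2\pi}L\Z$. The changes of origin made in \eqref{glue} are integer shifts. They multiply $\phi_{c,\tau}$ and $\psi_{c,\tau}$ by factors that do not depend on $k$ and that equal $1$ for $\tau=0$. Put
\[
\delta(k)=\sup\big\{|\phi_{c,0}-\phi_{c',0}|:\ u\text{ is $k$-admissible},\ c\text{ and }c'\text{ are adjacent}\big\}.
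\]

\begin{lemma}\label{cont}
We have $\liminf\delta(k)=0$ as $k\to\infty$ in $2\pi\N$.
\end{lemma}

\begin{proof}
Suppose that $\delta(k)>\delta_0>0$ for all large $k\in2\pi\N$. Fix $s\in(0,1)$. The constants below do not depend on $s$.

\textbf{Step 1: limiting boundary data.} Consider the countably many numbers $H\sqrt{|\tau|}$, for all horizontal cylinders and all their frequencies. By Dirichlet's approximation theorem there are $t_n\to\infty$ such that $e^{it_nH\sqrt{|\tau|}}\to1$ for each of them. The gaps in the sequence $\sqrt{2k}$, $k\in2\pi\N$, tend to zero. So we can choose $k=k_n$ with $\sqrt{2k_n}-t_n\to s^{-1/2}$. For every $\tau<0$ we then have
\begin{equation}\label{phase}
\exp\big(iH\sqrt{k^2-(k+\tau)^2}\big)\longrightarrow\exp\big(iH\sqrt{|\tau|/s}\big).
\end{equation}

For these $k$ take admissible functions with $|\phi_{c,0}-\phi_{c',0}|\ge\delta_0$ for some adjacent pair. By Lemma \ref{key} and \eqref{rem}, their coefficients are bounded by a fixed polynomial in $|\tau|$. We pass to a subsequence along which all of them converge. From now on $\phi_{c,\tau}$, $\psi_{c,\tau}$, $\Phi_c$, $\Psi_c$, $P_c$ denote the limits. They satisfy \eqref{glue}, and
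\begin{equation}\label{gap}
|\phi_{c,0}-\phi_{c',0}|\ge\delta_0\quad\text{for some adjacent }c,c'.
\end{equation}
By \eqref{coef} and Lemma \ref{key},
\begin{equation}\label{lim}
\begin{gathered}
\sum_{\tau\le0}|\phi_{c,\tau}|^2+\sum_{\tau<0}\frac{|\psi_{c,\tau}|^2}{|\tau|}\le C,\qquad|P_c(x+i\eta)|\le C\eta^{-1/2},\\
\psi_{c,\tau}=-\sqrt\tau\,\phi_{c,\tau}\quad\text{for }\tau\ge0 .
\end{gathered}
\end{equation}
For large $\eta$ we have used here that the frequencies of $P_c$ are at least $2\pi/L_c$.

Let $c_-$ and $c_+$ be the lower and upper circles of a cylinder, and let $\tau<0$. Before the limit, the vector $(u_\tau,u_\tau'/\sqrt\nu)$ at $y=H$ is obtained from the same vector at $y=0$ by a rotation through the angle $H\sqrt\nu$, up to an error $O(\nu^{-1/2})$. Moreover $\nu\sim2k|\tau|$. By \eqref{phase}, there is therefore a solution $g_\tau$ of $sg_\tau''=\tau g_\tau$ such that
\begin{equation}\label{data}
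\begin{aligned}
g_\tau(0)&=\phi_{c_-,\tau},&\qquad\sqrt s\,g_\tau'(0)&=\psi_{c_-,\tau},\\
g_\tau(H)&=\phi_{c_+,\tau},&\qquad-\sqrt s\,g_\tau'(H)&=\psi_{c_+,\tau}.
\end{aligned}
\end{equation}

\textbf{Step 2: a better bound for positive frequencies.} Let $J$ be an edge bordered by $c$ and $c'$, and put $d(x)=\operatorname{dist}(x,\partial J)$ for $x\in J$. By \eqref{glue}, the boundary values of $P_c-P_{c'}$ and $D^{1/2}(P_c+P_{c'})$ agree on $J$ with series whose frequencies are nonpositive. So both functions continue holomorphically across $J$ to the lower half-plane. By \eqref{lim}, they are bounded by $C|\eta|^{-1/2}$ and $C|\eta|^{-1}$ respectively, for bounded $\eta$ of either sign.

Let $x\in J$ and $0<\eta\le d(x)$. The square roots of the moduli of these two functions are subharmonic in the disc with centre $x+i\eta$ and radius $d(x)$. The mean value inequality gives, at $x+i\eta$,
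\[
|P_c-P_{c'}|\le C(d(x)+\eta)^{-1/2},\qquad|D^{1/2}(P_c+P_{c'})|\le C(d(x)+\eta)^{-1}.
\]
For $\eta>d(x)$ the same bounds follow directly from \eqref{lim}. By \eqref{half} we get $|P_c(x+i\eta)|\le C(d(x)+\eta)^{-1/2}$. Integrating the square over a period, we find $\sum_{\tau>0}|\phi_{c,\tau}|^2e^{-2\tau\eta}\le C\log(2+1/\eta)$. Summation over dyadic blocks gives
\begin{equation}\label{l2}
\sum_{\tau>0}\tau^{-1/2}|\phi_{c,\tau}|^2\le C .
\end{equation}

\textbf{Step 3: a Schr\"odinger equation on $X$.} On each cylinder fix a smooth function $\chi(y)$ that equals $1$ near $0$ and vanishes for $y\ge H/2$. For $\tau\ge0$ put
\[
g_\tau(y)=\phi_{c_-,\tau}\,\chi(y)e^{-y\sqrt{\tau/s}}+\phi_{c_+,\tau}\,\chi(H-y)e^{-(H-y)\sqrt{\tau/s}}.
\]
By \eqref{lim}, the relations \eqref{data} now hold for all $\tau$. Define $w=\sum_\tau g_\tau(y)e^{i\tau x}$ on each cylinder. By \eqref{lim} and \eqref{l2}, $\|w\|\le C$. Inside the cylinders,
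\begin{equation}\label{schr}
i\partial_xw+s\partial_y^2w=q,\qquad\|q\|\le Cs .
\end{equation}
Indeed, $q$ arises only from the derivatives of $\chi$. The term with $\tau=0$ is $O(s)$, and the terms with $\tau>0$ are exponentially small in $\sqrt{\tau/s}$.

As a function of $y\in[0,H]$ with values in distributions in $x$, $w$ is smooth. By \eqref{data} and \eqref{glue}, neither $w$ nor $\partial_yw$ jumps across an open edge. Hence \eqref{schr} holds in $\mathcal D'(X\setminus\Sigma)$.

The level set $Y=\{x=1/2\}$ is a finite union of vertical circles, and the horizontal flow identifies $\{x\ne0\}\subset X$ with $(0,1)\times Y$. Expanding \eqref{schr} in Fourier series on $Y$, we see that $w\in C([0,1];L^2(Y))$ and
\[
\|w(x)-e^{-isxB}w(0)\|_{L^2(Y)}\le Cs,\qquad\|w(0)\|_{L^2(Y)}\le C .
\]
In $X$, the end $\{1\}\times Y$ is glued to $\{0\}\times Y$ by a piecewise translation. Let $\Pi$ be the unitary operator that it induces on $L^2(Y)$; it does not depend on $s$. Since \eqref{schr} holds across $\{x=0\}\setminus\Sigma$, the functions $w(0)$ and $\Pi w(1)$ agree as distributions outside a finite set. Both belong to $L^2(Y)$, so they are equal. Hence $\|(1-U_s)w(0)\|\le Cs$.

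\textbf{Step 4: the limit $s\to0$.} Let $s_0\to0$, and choose $s$ by Lemma \ref{aver}. Then $\|Qw(0)\|\le Cs_0^{1/8}$, and so $Qw\to0$ in $L^2(X)$. Fix a cylinder, a frequency $\tau<0$, and $\chi_1\in C_c^\infty(0,H)$ with integral one. The functions
\[
e_\pm=\chi_1(y)\exp\big(i\tau x\pm iy\sqrt{|\tau|/s}\big),
\]
extended by zero, are smooth on $X$ and satisfy $\|(sB-|\tau|)e_\pm\|=O(\sqrt s)$. Hence $(1-Q)e_\pm\to0$, and therefore $(w,e_\pm)\to0$. Now $g_\tau$ is a linear combination of $e^{\pm iy\sqrt{|\tau|/s}}$ with bounded coefficients, so both coefficients tend to zero. We conclude that $\phi_{c,\tau}\to0$ for all $c$ and all $\tau<0$.

By \eqref{lim} and \eqref{l2}, the distributions $\Phi_c$ converge along a subsequence. Their limits satisfy \eqref{gap} and the first relation in \eqref{glue}, and they contain only nonnegative frequencies. For adjacent circles, the holomorphic extensions of these limits to the upper half-plane therefore coincide. Letting $\eta\to\infty$, we find that the constant terms are equal. This contradicts \eqref{gap}.
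\end{proof}

\begin{lemma}\label{scar}
For every band $\mathcal B$ of a grid polygon there are $\lambda_n\to\infty$, $\eps_n\to0$ and functions $u_n$ in the spectral subspace of $A$ for $[\lambda_n-\eps_n,\lambda_n+\eps_n]$, such that
\[
\|u_n\|_{L^2(\Omega)}=1,\qquad\|u_n\|_{L^2(\Omega\setminus\mathcal B)}\to0 .
\]
\end{lemma}

\begin{proof}
Let $Z$ be a cylinder over $\mathcal B$, with direction $\theta$, length $L$ and height $H$. Let $\mathcal Z$ be the set of cylinders $gZ$ with $g\in\mathcal D$, $g\theta=\pm\theta$. They are horizontal and lie over $\mathcal B$. Let $k\to\infty$ in $2\pi\N$ with $\delta(k)\to0$. Put $\lambda=k^2+(2\pi/H)^2$ and
\[
V=e^{ikx}\sin(2\pi y/H)\ \text{ on each }Z'\in\mathcal Z,\qquad V=0\ \text{ elsewhere}.
\]
For $u\in D(A_X)$, two integrations by parts in $y$ give
\[
((A_X-\lambda)u,V)=\frac{2\pi L}H\sum_{Z'\in\mathcal Z}\big(\phi_{c_+(Z'),0}-\phi_{c_-(Z'),0}\big).
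\]

Every angle of a grid polygon is $\pi m/n$ in lowest terms with $n\in\{2,4\}$. The reflections in the two sides at any vertex thus generate a group that contains $\iota=-\mathrm{Id}$. Consequently $\iota$ fixes every point of $\Sigma$, and so preserves each component of $\Gamma$. It permutes $\mathcal Z$, and it maps $c_+(Z')$ to $c_-(\iota Z')$. These two circles are therefore joined by a chain of adjacent circles. Pairing the terms accordingly, we obtain
\[
|((A_X-\lambda)u,V)|\le C\delta(k)\big(\|u\|+\|(A_X-\lambda)u\|\big).
\]
Choose positive $\eps\to0$ with $\delta(k)/\eps\to0$. Let $\mathcal P$ be the spectral projection of $A_X$ for the complement of $[\lambda-\eps,\lambda+\eps]$. Taking $u=(A_X-\lambda)^{-1}\mathcal PV$, we get $\|\mathcal PV\|\le C\delta(k)/\eps\to0$.

The function $\widetilde V=\sum_{g\in\mathcal D}(\det g)\,V\circ g$ is odd and vanishes almost everywhere outside $\varpi^{-1}(\mathcal B)$. Since $\mathcal D$ commutes with $A_X$, we also have $\mathcal P\widetilde V\to0$. The stabilizer of $\theta$ in $\mathcal D$ is trivial or is generated by a reflection $r$. In the second case $r$ preserves $x$, permutes $\mathcal Z$ and changes $y$ into $H-y$, so $V\circ r=-V$. Hence the terms of $\widetilde V$ with the same value of $g^{-1}\theta$ are equal. Terms with different values are asymptotically orthogonal, by the Riemann--Lebesgue lemma. So $\|\widetilde V\|$ is bounded away from zero. The functions $(1-\mathcal P)\widetilde V$, normalized and regarded as functions on $\Omega$, have the required properties.
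\end{proof}

It remains to pass from these spectral statements to \eqref{eq}. By \eqref{hf2}, $f(0)=0$ and $f'(0)\ge0$. Put
\[
\alpha_1=\alpha+f'(0),\qquad f_1(s)=f(s)-f'(0)s,\qquad\Lambda=(A^2+\alpha_1)^{1/2},
\]
and give $\mathcal H$ the norm $(\|\Lambda u\|^2+\|v\|^2)^{1/2}$. The operator $\mathcal A(u,v)=(v,-\Lambda^2u-av)$ has compact resolvent and generates a contraction semigroup $S(t)$. By the theorem of Gearhart and Pr\"uss \cite{Pr}, $\|S(t)\|$ decays exponentially if and only if
\begin{equation}\label{GP}
\|U\|_{\mathcal H}\le C\|(\mathcal A-i\beta)U\|_{\mathcal H}\quad\text{for all }U\in D(\mathcal A),\ \beta\in\R .
\end{equation}

The next proof follows the scheme of \cite{JL,Lo}, in which the time regularity of complete trajectories \cite{HR} leads to unique continuation. We give the details because the domain has corners and $f$ need not be analytic. We use a theorem of Filippas, Laurent and L\'eautaud (\cite[Appendix B]{FLL}; the global form is stated in \cite[Section 3]{Lo}): \emph{if $q$ is of Gevrey class $2$ in $t\in(0,T)$ with values in $L^\infty(\Omega)$, then a smooth solution of $v_{tt}+\Delta^2v+qv=0$ in $(0,T)\times\Omega$ that vanishes on $(0,T)\times\omega$, with $\omega$ open and nonempty, vanishes identically.}

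\begin{lemma}\label{nonlin}
If \eqref{res} holds, then the energy of \eqref{eq}--\eqref{bc} decays exponentially.
\end{lemma}

\begin{proof}
\textbf{Step 1: the linear equation.} Suppose that $\|(u,v)\|_{\mathcal H}=1$ and $(\mathcal A-i\beta)(u,v)\to0$ along a sequence. By conjugation we may assume $\beta\ge0$. The real part of the scalar product with $(u,v)$ shows that $\sqrt a\,v\to0$. Then $w_\pm=v\pm i\Lambda u$ satisfy $(\Lambda\mp\beta)w_\pm\to0$. Hence $w_-\to0$ and $\sqrt a\,w_+\to0$. Since $A$ is a Lipschitz function of $\Lambda$, we have $(A-\lambda)w_+\to0$ for suitable real $\lambda$. By \eqref{res}, $w_+\to0$, a contradiction. So \eqref{GP} holds, and $S(t)$ decays exponentially.

\textbf{Step 2: reduction to a complete trajectory.} On bounded sets, $E$ is comparable to $\|(u,u_t)\|_{\mathcal H}^2$, and $\|f_1(u)\|\le C\|\Lambda u\|^2$. Duhamel's formula and Gronwall's inequality therefore give \eqref{decay} for $E(0)\le\delta$, with some $\delta,\gamma>0$. It is enough to show that all solutions with $E(0)\le E_0$ reach the level $E\le\delta$ within a common time.

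If this fails, there are solutions with $\delta\le E\le E_0$ on arbitrarily long intervals. Choosing subintervals and translating time, we obtain solutions $U_n=(u_n,\partial_tu_n)$ on $[-n,n]$ with
\[
\delta\le E\le E_0,\qquad\int_{-n}^n\int_\Omega a|\partial_tu_n|^2\to0 .
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $u_n$ converges in $L^\infty(\Omega)$, locally uniformly in $t$, to a function $u$. Duhamel's formula on $[-n,t]$ shows that $U_n(t)$ converges in $\mathcal H$ to
\begin{equation}\label{duh}
U(t)=\int_{-\infty}^tS(t-\sigma)\big(0,-f_1(u(\sigma))\big)\,d\sigma .
\end{equation}
Thus $U=(u,u_t)$ is a bounded solution on $\R$, with $E\ge\delta$ and $u_t=0$ on $\R\times\omega$.

\textbf{Step 3: Gevrey regularity.} Suppose that the first $j-1$ time derivatives of $U$ are bounded and continuous in $\mathcal H$. Then $\partial_t^ju$ and $\partial_t^jf_1(u)$ are bounded and continuous in $L^2$, and by \eqref{duh} so is $\partial_t^jU$ in $\mathcal H$. By induction this holds for all $j$. Writing $\sup_t\|\partial_t^jf_1(u)\|=(j!)^2b_j$, we get from \eqref{duh}
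\[
\sup_t\|\partial_t^ju\|_{L^\infty}+\sup_t\|\partial_t^{j+1}u\|\le C(j!)^2b_j .
\]
We insert this in Fa\`a di Bruno's formula
\[
\partial_t^jf_1(u)=f_1'(u)\partial_t^ju+\sum_{l=2}^j\frac{f_1^{(l)}(u)}{l!}\sum_{\substack{j_1+\dots+j_l=j\\ j_i\ge1}}\frac{j!}{j_1!\cdots j_l!}\,\partial_t^{j_1}u\cdots\partial_t^{j_l}u ,
\]
estimating the first term in $L^2$ and the others in $L^\infty$. By \eqref{hf1} and the inequality $l!\,j_1!\cdots j_l!\le j!$,
\[
b_j\le Cb_{j-1}+\sum_{l=2}^jC^l\sum_{\substack{j_1+\dots+j_l=j\\ j_i\ge1}}b_{j_1}\cdots b_{j_l}\qquad(j\ge1).
\]
So $b_j$ is at most the $j$th Taylor coefficient of the solution $\Theta(\xi)$, with $\Theta(0)=0$, of
\[
\Theta=C\xi(b_0+\Theta)+\sum_{l\ge2}(C\Theta)^l .
\]
This solution is analytic near $0$ by the implicit function theorem. Hence $b_j\le C^{j+1}$. It follows that $u$, and by the same formula $f'(u)$, are of Gevrey class $2$ in $t$ with values in $L^\infty(\Omega)$.

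By interior elliptic regularity, $u$ is smooth in $\R\times\Omega$. The function $v=u_t$ solves $v_{tt}+\Delta^2v+(\alpha+f'(u))v=0$ and vanishes on $\R\times\omega$, where $\omega\ne\emptyset$ by \eqref{res}. The theorem quoted above gives $u_t=0$. Multiplying the equation by $u$, we obtain $\|Au\|^2+\alpha\|u\|^2+\int_\Omega uf(u)=0$. By \eqref{hf2}, $u=0$, which contradicts $E\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be any of the polygons in the theorem, and assume (i). Lemma \ref{suff} gives \eqref{res}, and Lemma \ref{nonlin} gives (ii). For a self-adjoint operator and a bounded observation operator, the estimate \eqref{res} is equivalent to observability of the unitary group in some finite time \cite[Theorem 5.1]{Mi}. This gives (iii).

Now let $\Omega$ be a grid polygon, and suppose that $a$ vanishes on a band. The functions $u_n$ of Lemma \ref{scar} satisfy $\sqrt a\,u_n\to0$ and $\|e^{-itA}u_n-e^{-it\lambda_n}u_n\|\le|t|\eps_n$. So (iii) fails for every $T$. Put $\beta_n=(\lambda_n^2+\alpha_1)^{1/2}$ and $U_n=(u_n/(i\beta_n),u_n)$. Then $\|U_n\|_{\mathcal H}\ge1$ and
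\[
\|(\mathcal A-i\beta_n)U_n\|_{\mathcal H}\le\beta_n^{-1}\|(A^2-\lambda_n^2)u_n\|+\|au_n\|\to0 .
\]
Thus \eqref{GP} fails, and $S(t)$ does not decay exponentially. Suppose that (ii) holds. Apply \eqref{decay} to the data $\epsilon U_0$, with $U_0\in\mathcal H$ real, divide by $\epsilon^2$, and let $\epsilon\to0$. Since $f_1(s)=O(s^2)$, we obtain $\|S(t)U_0\|_{\mathcal H}^2\le Ce^{-\gamma t}\|U_0\|_{\mathcal H}^2$. This is a contradiction, so (ii) fails as well.
\end{proof}

\begin{remark}\label{rhombus}
The use of $\iota$ in Lemma \ref{scar} is essential. Let $\Omega$ be the rhombus with vertices $0$, $1$, $1+e^{i\pi/3}$, $e^{i\pi/3}$. The rectangle $\mathcal B=(\frac12,1)\times(0,\frac{\sqrt3}2)$ is a band. Let $a$ be the indicator function of $\Omega\setminus\overline{\mathcal B}$, so that (i) fails. We claim that \eqref{res}, and hence (ii) and (iii), still hold.

Suppose that $(A-\lambda)u\to0$ and $\sqrt a\,u\to0$, and let $\sigma$ be the reflection in the short diagonal. The function $u-u\circ\sigma$ satisfies Dirichlet conditions on an equilateral triangle, and it tends to zero near the vertex $0$. This triangle unfolds to a flat torus, where \eqref{res} holds for every nonempty open set \cite{Ja,AM}. So $u-u\circ\sigma\to0$, and $u\to0$ outside $\mathcal B\cap\sigma\mathcal B$. The closure of $\mathcal B\cap\sigma\mathcal B$ touches $\partial\Omega$ only at two points, so its complement meets every band. Lemma \ref{suff} now gives $u\to0$.
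\end{remark}

\end{document}
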